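\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{ntheorem}{Theorem}
\renewcommand{\thentheorem}{\Alph{ntheorem}}
\newtheorem{ncorollary}[ntheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\ind}{ind}
\def\C{\mathcal{C}}
\def\F{\mathcal{F}}
\def\FF{\mathbf{F}}
\def\CC{\mathbf{C}}
\def\QQ{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\G{\Gamma}
\def\cH{\check H}

\title{On the dimension of Borel Anosov subgroups of $\SL(d,\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

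\begin{document}

\begin{abstract}
We bound the cohomology of compact antipodal subsets of the full flag manifold of $\R^d$, for every $d\ge 2$. Let $\nu\ge 1$ be the least integer such that $d\not\equiv 0,\pm1 \bmod 2^{\nu+2}$. We deduce that Borel Anosov subgroups of $\SL(d,\R)$ have mod $2$ virtual cohomological dimension at most $2^\nu$, and that their boundaries carry no integral cycles in degrees above $2\nu+1$. In particular, Borel Anosov Coxeter groups and Poincar\'e duality groups have rational dimension at most $2\log_2(d+1)$. The case $\nu=1$ recovers Dey's partial answer to Sambarino's question.
\end{abstract}

\maketitle

\section{Introduction}

Anosov subgroups, introduced by Labourie \cite{Lab} and Guichard--Wienhard \cite{GW}, are hyperbolic subgroups of semisimple Lie groups whose Gromov boundaries sit in a flag manifold as sets of pairwise transverse flags. In $\SL(d,\R)$ the strongest condition of this kind is the {\em Borel Anosov} condition, for which the flags are complete.

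Sambarino asked whether a Borel Anosov subgroup of $\SL(d,\R)$ must be virtually free or virtually a surface group. Canary--Tsouvalas \cite{CT} proved this for $d=3,4$, Tsouvalas \cite{Ts} for $d\equiv 2 \bmod 4$, and Dey \cite{Dey} for all $d\not\equiv 0,\pm1 \bmod 8$. In the remaining dimensions, Evans--Riestenberg \cite{ER} found spheres of pairwise transverse flags of dimension at least $3$, so the obstruction used in those papers disappears. The general bound on the cohomological dimension available for these $d$ is about $d/2$ \cite{CT}.

We show that Dey's obstruction is the first of a sequence of obstructions, which together cover every $d$. Throughout, $d\ge 2$, and
\begin{equation}\label{eqn:nu}
 \nu=\nu(d)\coloneqq\min\{j\ge 1 \mid d\not\equiv 0,\pm1 \bmod 2^{j+2}\},\qquad m\coloneqq 2^{\nu}.
\end{equation}
Thus $m=2$ exactly in the dimensions treated by Dey, $m=4$ for $d\equiv 7,8,9 \bmod 16$, and $m=8$ for $d\equiv 15,16,17 \bmod 32$. Our bounds depend on $d$ only through $\nu$.

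\medskip
We consider three questions.
\begin{enumerate}
 \item In which degrees can a compact set of pairwise transverse flags have cohomology? See \S\ref{subsec:antipodal}.
 \item How large can the cohomological dimension of a Borel Anosov subgroup be? See \S\ref{subsec:Borel}.
 \item Which hyperbolic spaces have uniformly regular quasi-isometric embeddings into the symmetric space of $\SL(d,\R)$? See \S\ref{subsec:URU}.
\end{enumerate}

\subsection{Antipodal subsets}\label{subsec:antipodal}

Let $\F_d$ be the manifold of complete flags $\sigma=(\sigma^{(1)}\subset\dots\subset\sigma^{(d)})$ in $\R^d$. Two flags $\sigma,\hat\sigma$ are {\em antipodal} if $\sigma^{(k)}\cap\hat\sigma^{(d-k)}=0$ for all $k$. The flags antipodal to $\sigma$ form an open cell $\C_\sigma$. A set $\Lambda\subset\F_d$ is {\em antipodal} if any two of its points are, and {\em maximally antipodal} if, in addition, it lies in no cell $\C_\sigma$. We write $\cH^*$ for \v Cech cohomology.

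\begin{ntheorem}\label{thm:main}
Let $\Lambda\subset\F_d$ be a compact antipodal set.
\begin{enumerate}[label=(\roman*)]
 \item $\cH^n(\Lambda;\FF_2)=0$ for all $n\ge m$. If $\cH^{m-1}(\Lambda;\FF_2)\ne0$, then $\Lambda$ is maximally antipodal.
 \item $\Hom(\cH^n(\Lambda;\Z),\Z)=0$ for all $n\ge 2\nu+2$.
\end{enumerate}
\end{ntheorem}

We think of a homomorphism $\cH^n(\Lambda;\Z)\to\Z$ as an integral $n$-cycle in $\Lambda$. No regularity of $\Lambda$ is assumed. This matters for the applications, since the boundary of a hyperbolic group can have large dimension without containing spheres of large dimension.

\begin{remark}\label{rem:sharp}
Let $d\equiv0,\pm1\bmod 8$. Write $\nu=4a+b$ with $0\le b\le3$, and let $\rho(m)=8a+2^b$ be the Radon--Hurwitz number. By \cite{ER}, $\F_d$ contains an antipodal sphere of dimension $\rho(m)-1$. So the degrees in (i) are optimal for $m=4,8$, as they are for $m=2$. This covers all $d\not\equiv0,\pm1\bmod 32$. The degree in (ii) is optimal for $\nu\equiv3\bmod4$, and it is within $2$ of the optimal one for every $d$.
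\end{remark}

Dey proved that, for $m=2$, antipodal circles are {\em locally} maximally antipodal, and left open whether they are maximally antipodal \cite[\S1.1]{Dey}. For $d\equiv2\bmod4$ this follows from \cite{Ts}, as noted in \cite{ER}. Theorem \ref{thm:main}(i) with $m=2$ gives the other cases as well.

\begin{ncorollary}\label{cor:circle}
If $d\not\equiv0,\pm1\bmod8$, then every antipodal circle in $\F_d$ is maximally antipodal.
\end{ncorollary}

\subsection{Borel Anosov subgroups}\label{subsec:Borel}

A finitely generated subgroup $\G<\SL(d,\R)$ is {\em Borel Anosov} if all ratios of consecutive singular values of $\gamma\in\G$ grow at least exponentially in the word length of $\gamma$. Such a group is hyperbolic, and its boundary $\partial_\infty\G$ is equivariantly homeomorphic to an antipodal subset of $\F_d$, called its {\em limit set} \cite{KLP,BPS}. We use nothing else about it. For a commutative ring $R$, let $\vcd_R\G$ denote the cohomological dimension over $R$ of a torsion-free subgroup of finite index.

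\begin{ntheorem}\label{thm:groups}
Let $\G$ be a Borel Anosov subgroup of $\SL(d,\R)$.
\begin{enumerate}[label=(\roman*)]
 \item $\vcd_{\FF_2}\G\le m$. If equality holds, then $\G$ is one-ended, its limit set is maximally antipodal, and $\vcd_{\FF_2}\G'<m$ for every quasiconvex subgroup $\G'<\G$ of infinite index.
 \item $\Hom(H^q(\G;\Z\G),\Z)=0$ for all $q>2\nu+2$.
\end{enumerate}
\end{ntheorem}

For example, $\vcd_{\FF_2}\G\le4$ whenever $d\not\equiv0,\pm1\bmod16$, however large $d$ is. When $d$ is a power of two, (i) is only a linear bound, but (ii) is logarithmic for every $d$.

\begin{ncorollary}\label{cor:log}
Let $\G$ be a Borel Anosov subgroup of $\SL(d,\R)$, $d\ge3$, and let $q=\vcd_\QQ\G$. Suppose that $\G$ is commensurable to a Coxeter group, to a Poincar\'e duality group over $\Z$, or to a group with nonzero rational cohomology in degree $q$. Then
\[
 q\le 2\nu+2\le 2\log_2(d+1).
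\]
\end{ncorollary}

\begin{remark}
Our results are restrictions only. They do not decide Sambarino's question for $d\equiv0,\pm1\bmod8$, and we do not know whether a Borel Anosov subgroup of $\SL(d,\R)$ can have cohomological dimension $3$ or more. Our methods also see only the prime $2$, and we obtain no new bound on $\vcd_{\FF_p}$ for odd $p$.
\end{remark}

\subsection{Uniformly regular quasi-isometric embeddings}\label{subsec:URU}

Theorem \ref{thm:main} involves no group action. It therefore applies to uniformly regular quasi-isometric embeddings into $X_d=\SL(d,\R)/\SO(d)$, in the sense of Kapovich--Leeb--Porti \cite{KLP}. For a compact space $Y$, let $\dim_{\FF_2}Y$ be the supremum of those $n$ for which $\cH^n(Y,A;\FF_2)\neq0$ for some closed $A\subset Y$.

\begin{ntheorem}\label{thm:QI}
If a proper geodesic Gromov hyperbolic space $Z$ admits a uniformly regular quasi-isometric embedding into $X_d$, then $\dim_{\FF_2}\partial_\infty Z\le m-1$. If $\partial_\infty Z$ is a sphere, its dimension is also at most $2\nu+1$.
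\end{ntheorem}

\subsection*{Outline of this paper}

In Section \ref{sec:involution} we study the inversion $\iota$ on the intersection of two opposite open cells. Dey's main technical result is that $\iota$ preserves no connected component when $m=2$. We extend this to all $d$, as the vanishing of a power of the characteristic class of $\iota$. In Section \ref{sec:main} we prove Borsuk--Ulam theorems for arbitrary compact sets, in cohomology and in $K$-theory, and deduce Theorem \ref{thm:main}. Section \ref{sec:groups} contains the proofs of the remaining statements, and Section \ref{sec:further} two further consequences.

\section{The characteristic class of the inversion}\label{sec:involution}

Let $T$ be a paracompact space with a free involution $\tau$. Let $L$ be the real line bundle on $T/\tau$ associated with the double cover $T\to T/\tau$, let $L_\CC$ be its complexification, and put
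\[
 x\coloneqq w_1(L)\in \cH^1(T/\tau;\FF_2).
\]
These are natural under equivariant maps, and we use the same letters for every $T$. We write $v_2$ for the $2$-adic valuation and $K$ for complex $K$-theory. Let $r$ be the least common multiple of $\lfloor d/2\rfloor$ and $\lceil d/2\rceil$. By \eqref{eqn:nu}, neither of these two numbers is divisible by $2^{\nu+1}$, so
\begin{equation}\label{eqn:r}
 v_2(r)\le\nu .
\end{equation}

Fix antipodal flags $\sigma_\pm$, and let $U_d$ be the unipotent radical of the stabilizer of $\sigma_-$. The map $u\mapsto u\sigma_+$ is a diffeomorphism $U_d\to\C_{\sigma_-}$, whose inverse we denote by $\sigma\mapsto u_\sigma$. Let
\[
 \Omega_d\coloneqq\{u\in U_d\mid u\sigma_+\in\C_{\sigma_+}\}\cong\C_{\sigma_-}\cap\C_{\sigma_+}.
\]
The pair $(\sigma_+,u\sigma_+)$ is antipodal if and only if $(u^{-1}\sigma_+,\sigma_+)$ is. So $\iota(u)=u^{-1}$ preserves $\Omega_d$. It acts freely there, because the identity is not in $\Omega_d$.

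\begin{theorem}\label{thm:iota}
The class $x^{m-1}$ vanishes in $H^{m-1}(\Omega_d/\iota;\FF_2)$.
\end{theorem}

For $m=2$ this says that the double cover $\Omega_d\to\Omega_d/\iota$ is trivial, that is, that $\iota$ preserves no component. This is Dey's theorem \cite[\S2]{Dey}, which he proved using the Shapiro--Shapiro--Vainshtein classification of the components, and by computer for $d=5$. The proof below uses neither.

\subsection{Even and odd frames}

The next lemma adapts an argument of Friedland--Robbin--Sylvester \cite{FRS} about linear families of matrices with simple spectrum.

\begin{lemma}\label{lem:frames}
Let $f:T\to\F_d$ be a continuous map such that $f(t)$ and $f(\tau t)$ are antipodal for all $t$. Suppose that the line bundles $f(t)^{(i)}/f(t)^{(i-1)}$, $1\le i\le d$, are trivial over $T$. Then $x^m=0$. If $T$ is compact, then also $r(1-L_\CC)=0$ in $K(T/\tau)$.
\end{lemma}

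\begin{proof}
By antipodality, $\R^d$ is the direct sum of the lines
\[
 \ell_i(t)=f(t)^{(i)}\cap f(\tau t)^{(d+1-i)},\qquad 1\le i\le d,
\]
and $\ell_i(t)$ projects isomorphically onto $f(t)^{(i)}/f(t)^{(i-1)}$. So we may choose unit vectors $e_i(t)\in\ell_i(t)$ continuously in $t$. Note that $\ell_i(\tau t)=\ell_{d+1-i}(t)$. For $i\le\lfloor d/2\rfloor$, the vectors
\[
 e_i(t)+e_i(\tau t)\quad\text{and}\quad e_i(t)-e_i(\tau t)
\]
therefore form a basis of $\ell_i(t)\oplus\ell_{d+1-i}(t)$. The first is even under $\tau$ and the second is odd. If $d=2i-1$, the middle vector satisfies $e_i(\tau t)=\pm e_i(t)$, with a locally constant $\tau$-invariant sign.

Hence $T$ is the disjoint union of at most two invariant open sets, on each of which we have a continuous basis of $\R^d$ with $k$ odd and $d-k$ even vectors, where $k=\lfloor d/2\rfloor$ or $k=\lceil d/2\rceil$. On the corresponding part of $T/\tau$, this basis is an isomorphism of vector bundles
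\[
 L^{\oplus k}\oplus\R^{d-k}\cong\R^d .
\]
Taking Stiefel--Whitney classes gives $(1+x)^k=1$. For $j=2^{v_2(k)}$ the coefficient $\binom kj$ is odd, so $x^j=0$, and $j\le m$ by \eqref{eqn:r}. Complexifying gives $k(1-L_\CC)=0$, and $k$ divides $r$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:iota}}

The class $x$ vanishes on the image of any component of $\Omega_d$ that $\iota$ does not preserve. Since $m\ge2$, it suffices to consider an $\iota$-invariant component $\Omega$. Let $T$ be its suspension, obtained from $\Omega\times[-1,1]$ by collapsing each end to a point, with the free involution $\tau(u,t)=(u^{-1},-t)$. This is a simply connected CW complex.

Choose a contraction $h_s:\C_{\sigma_+}\to\C_{\sigma_+}$, $0\le s\le1$, with $h_0=\mathrm{id}$ and $h_1\equiv\sigma_-$. Write $u^s=\exp(s\log u)$, and define a continuous map $f:T\to\F_d$ by
\[
 f(u,t)=\begin{cases}
  \sigma_+ & \text{if } \tfrac12\le t\le1,\\
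  u^{t-1/2}\sigma_+ & \text{if } -\tfrac12\le t\le\tfrac12,\\
  h_{-2t-1}(u^{-1}\sigma_+) & \text{if } -1\le t\le-\tfrac12.
 \end{cases}
\]
For $|t|\le\frac12$, the pair $\big(f(u,t),f(u^{-1},-t)\big)$ is the translate of $(\sigma_+,u\sigma_+)$ by $u^{t-1/2}$. For $|t|\ge\frac12$, one of its members is $\sigma_+$ and the other lies in $\C_{\sigma_+}$. So the pair is always antipodal. Real line bundles on $T$ are trivial, so Lemma \ref{lem:frames} applies: the characteristic class $x_T$ of $\tau$ satisfies $x_T^m=0$.

Now $T/\tau$ is the Thom space of the line bundle $L$ over the connected manifold $\Omega/\iota$. The only nonzero element of $H^1(T/\tau;\FF_2)$ is the Thom class $\theta$. As $T$ is connected, $x_T=\theta$. The Thom class satisfies $\theta^2=x\theta$, where $x=w_1(L)$. Thus $x^{m-1}\theta=\theta^m=0$, and the Thom isomorphism gives $x^{m-1}=0$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

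For a compact set $Y\subset\R^N$ and $\delta>0$, let
\[
 P_\delta(Y)=\{(y,y')\in Y\times Y : |y-y'|\ge\delta\},
\]
with the involution $\tau$ that exchanges the factors. We show that relations like those of Lemma \ref{lem:frames} on the spaces $P_\delta(Y)/\tau$ restrict the cohomology of $Y$.

\subsection{Reduction to manifolds}\label{subsec:setup}

By a {\em neighborhood} of $Y$ we mean a compact polyhedral neighborhood in $\R^N$. Every \v Cech class on $Y$ extends to some neighborhood.

Suppose that a relation $x^n=0$, or $k(1-L_\CC)=0$, holds on $P_\delta(Y)/\tau$ for all $\delta$. Given a neighborhood $Q'$, choose $\delta>0$ so that $Q'$ contains all points within $2\delta$ of $Y$. As neighborhoods $Q$ shrink to $Y$, the compact sets $P_\delta(Q)$ shrink to $P_\delta(Y)$. By continuity of \v Cech cohomology and of $K$-theory, there is a neighborhood $Q$, lying within $\delta$ of $Y$, such that the relation holds on $P_\delta(Q)/\tau$. We call such a $Q$ {\em small} in $Q'$.

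Let $f:M\to Q$ be a continuous map from a closed smooth manifold. The group $G=\Z/2$ acts on $M^2=M\times M$ by exchanging the factors, and its fixed set is the diagonal $\Delta\cong M$. Write $M^2=A\cup B$, where
\[
 A=\{(p,p'):|f(p)-f(p')|\ge\delta\},\qquad B=\{(p,p'):|f(p)-f(p')|\le\delta\}.
\]
The set $A$ maps equivariantly to $P_\delta(Q)$, so the relation holds on $A/G$. On $B$ we have the midpoint map
\[
 \mu:B\to Q',\qquad \mu(p,p')=\tfrac12\big(f(p)+f(p')\big).
\]
It is $G$-invariant, it equals $f$ on $\Delta$, and it is homotopic in $Q'$, along straight segments, to $(p,p')\mapsto f(p)$.

Let $h_G$ denote Borel equivariant \v Cech cohomology with $\FF_2$ coefficients in the first case, and equivariant $K$-theory in the second. Let $h$ be the corresponding nonequivariant theory. Let $\kappa\in h_G(\mathrm{pt})$ be $x^n\in\FF_2[x]$, with $n\ge1$, or $k(1-\epsilon)\in R(G)$, where $\epsilon$ is the sign representation. In both cases $\kappa$ becomes zero when the action is forgotten.

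Since $\kappa$ vanishes on $A$, we may choose a lift $e\in h_G(M^2,A)$ of $\kappa\in h_G(M^2)$. By excision, $h_G(M^2,A)=h_G(B,A\cap B)$ is a module over $h_G(B)$. For $a\in h(Q')$, let $c(a)\in h_G(M^2)$ be the image of $e\cdot\mu^*a$. The map $c$ is additive, and
\begin{equation}\label{eqn:c}
 c(a)|_\Delta=\kappa\cdot f^*a,\qquad c(a)\text{ maps to }0\text{ in }h(M^2).
\end{equation}
For the second assertion, forget the action. Then $\mu^*a$ is the restriction of the class $f^*a\times1\in h(M^2)$, so $c(a)$ is the product of this class with the image of $\kappa$, which is zero.

\subsection{Cohomology with $\FF_2$ coefficients}

For a sphere, the following statement is the Borsuk--Ulam theorem.

\begin{proposition}\label{prop:BU}
Let $Y\subset\R^N$ be compact and let $n\ge1$. If $x^n=0$ on $P_\delta(Y)/\tau$ for all $\delta>0$, then $\cH^n(Y;\FF_2)=0$.
\end{proposition}

\begin{proof}
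Otherwise there are a neighborhood $Q'$ and a class $a\in H^n(Q';\FF_2)$ whose restriction to $Y$ is nonzero. Let $Q$ be small in $Q'$. Then $a|_Q\ne0$. By Thom \cite{Thom}, mod $2$ homology classes are represented by manifolds. So there are a closed smooth $n$-manifold $M$ and a map $f:M\to Q$ with $\int_Mf^*a=1$.

Consider $c(a)\in H^{2n}_G(M^2;\FF_2)$. Its equivariant integral over $M^2$ has degree zero, so it equals the ordinary integral, which vanishes by \eqref{eqn:c}. On the other hand, the normal bundle of $\Delta$ is $TM$ with $G$ acting by $-1$, and its equivariant Euler class is $\sum_iw_i(M)x^{n-i}$. The localization formula \cite[\S5.3]{AP} gives
\[
 \int_{M^2}c(a)=\int_M\frac{x^n\,f^*a}{x^n+w_1(M)x^{n-1}+\dots+w_n(M)}=\int_Mf^*a=1,
\]
because $f^*a$ has top degree on $M$. This is a contradiction.
\end{proof}

\subsection{Integral cycles}

For a sphere, the next statement reflects the fact that $1-L_\CC$ has order $2^{\lfloor n/2\rfloor}$ in $K(\R P^n)$ \cite{Adams}. For general $Y$ there is a difficulty: only a multiple of a given cycle need be represented by a $K$-oriented manifold, and this multiple could absorb the power of two that we want to detect. We get around this by iterating over a shrinking sequence of neighborhoods. Each step is a geometric form of Atiyah's description of the Adams operation $\psi^2$ by the involution of a square \cite{Atiyah}. Walker \cite{Walker} used the same description to obtain exponential bounds in commutative algebra.

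\begin{proposition}\label{prop:K}
Let $Y\subset\R^N$ be compact and let $k\ge1$. Suppose that $k(1-L_\CC)=0$ in $K(P_\delta(Y)/\tau)$ for all $\delta>0$. If $\Hom(\cH^n(Y;\Z),\Z)\ne0$, then $2^{\lfloor n/2\rfloor}$ divides $k$.
\end{proposition}

We use the following standard fact. If $Q$ is a finite complex, every homomorphism $K(Q)\to\Z$ is an integral combination of homomorphisms
\begin{equation}\label{eqn:phi}
 \varphi_{M,f}(a)=\int_M\ch(f^*a)\Td(M),
\end{equation}
where $M$ is a closed, even-dimensional, stably almost complex manifold and $f:M\to Q$ is continuous. Indeed, $K_0(Q)\to\Hom(K(Q),\Z)$ is onto by the universal coefficient theorem, and even-dimensional complex bordism maps onto $K_0(Q)$ by the Conner--Floyd theorem \cite{CF}.

\begin{lemma}\label{lem:index}
Let $Y$ and $k$ satisfy the first hypothesis of Proposition \ref{prop:K}, and let $Q$ be small in $Q'$. For every $f:M\to Q$ as in \eqref{eqn:phi}, there is a homomorphism $\varphi':K(Q')\to\Z$ such that
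\[
 2^s\varphi'(a)=k\,\varphi_{M,f}(a)\qquad\text{whenever }\ch(a)\in H^{2s}(Q';\QQ).
\]
\end{lemma}

\begin{proof}
Let $\dim M=2D$. Choose $l$ so that $E=TM\oplus\R^{2l}$ carries the given complex structure, and let $t_1,\dots,t_{D+l}$ be the Chern roots of $E$. Then $(M\times\CC^l)^2$ has a $G$-invariant almost complex structure. We multiply by the equivariant Thom class of $\CC^l\oplus\CC^l$ and push forward to a point. This defines the topological index
\[
 \ind:K_G(M^2)\to R(G)=\Z\oplus\Z\epsilon,
\]
which commutes with forgetting the action. By \eqref{eqn:c}, $\ind c(a)$ has virtual dimension zero. So $\ind c(a)=\varphi'(a)(1-\epsilon)$ for a homomorphism $\varphi':K(Q')\to\Z$, and the trace of the involution on $\ind c(a)$ is $2\varphi'(a)$.

We compute this trace by the Atiyah--Segal fixed point formula \cite{AS}. The fixed set is $M\times\CC^l$, and its normal bundle is $E$, with $G$ acting by $-1$. On the fixed set, the Thom class of $\CC^l\oplus\CC^l$ restricts to $(1-\epsilon)^l$ times the Thom class of $\CC^l$, and $c(a)$ restricts to $k(1-\epsilon)f^*a$. Hence
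\begin{align*}
 2\varphi'(a)
 &=2k\cdot2^l\int_M\ch(f^*a)\prod_{j=1}^{D+l}\frac{t_j}{(1-e^{-t_j})(1+e^{-t_j})}\\
 &=2k\cdot2^{-D}\int_M\ch(f^*a)\prod_{j=1}^{D+l}\frac{2t_j}{1-e^{-2t_j}}.
\end{align*}
The component of the last product in degree $2i$ is $2^i$ times that of $\Td(M)$. If $\ch(a)$ has pure degree $2s$, only $i=D-s$ contributes, and we obtain $\varphi'(a)=k\,2^{-s}\varphi_{M,f}(a)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:K}]
First let $n=2s$, and suppose that $v_2(k)<s$. Choose a homomorphism $\lambda:\cH^n(Y;\Z)\to\Z$, a neighborhood $Q_0$, and a class $b\in H^n(Q_0;\Z)$ with $\lambda(b|_Y)\ne0$. After replacing $b$ by a nonzero multiple, there is a class $a\in K(Q_0)$ with $\ch(a)=b$ in rational cohomology.

For a neighborhood $Q\subset Q_0$, let $g(Q)$ be the supremum of the integers $j\ge0$ such that $a|_Q$ is divisible by $2^j$ modulo torsion. Since $K(Q)$ is finitely generated,
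\[
 g(Q)=\min\{v_2(\varphi(a))\mid\varphi\in\Hom(K(Q),\Z)\}.
\]
These numbers are bounded independently of $Q$. Indeed, suppose that $a|_Q=2^ja'$ modulo torsion. The class $s!\ch_s(a')$ is an integral polynomial in the Chern classes of $a'$. So $s!\,b|_Q$ is divisible by $2^j$ modulo torsion, and $2^j$ divides the nonzero integer $s!\,\lambda(b|_Y)$.

Choose $Q'\subset Q_0$ with $g(Q')$ maximal, and let $Q$ be small in $Q'$. For every $f:M\to Q$ as in \eqref{eqn:phi}, Lemma \ref{lem:index} gives
\[
 v_2(\varphi_{M,f}(a))=v_2(\varphi'(a))+s-v_2(k)\ge g(Q')+1.
\]
The $\varphi_{M,f}$ generate $\Hom(K(Q),\Z)$. Thus $g(Q)>g(Q')$, a contradiction.

Now let $n$ be odd. The space $P_\delta(Y\times S^1)$ is the union of two closed invariant sets, which map equivariantly to $P_{\delta/2}(Y)$ and to $P_{\delta/2}(S^1)$. The class $k(1-L_\CC)$ vanishes on the quotient of the first. The class $1-L_\CC$ vanishes on the quotient of the second, because the unordered pairs of distinct points of $S^1$ form a M\"obius band, on which complex line bundles are trivial. So the product
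\[
 k(1-L_\CC)^2=2k(1-L_\CC)
\]
vanishes on $P_\delta(Y\times S^1)/\tau$. The group $\cH^n(Y;\Z)$ is a direct summand of $\cH^{n+1}(Y\times S^1;\Z)$. By the even case, $2^{(n+1)/2}$ divides $2k$.
\end{proof}

\subsection{Conclusion of the proof}

It remains to check the triviality hypothesis of Lemma \ref{lem:frames}. We use an observation of Dey, recorded in \cite{ER}: an antipodal set that is not maximal lies in a contractible subset of $\F_d$.

\begin{lemma}\label{lem:orient}
If a compact antipodal set $\Lambda\subset\F_d$ is not homeomorphic to a circle, then the line bundles $\sigma^{(i)}/\sigma^{(i-1)}$ are trivial over $\Lambda$.
\end{lemma}

\begin{proof}
We may assume that $\Lambda$ has at least two points. For each $\sigma\in\Lambda$, the bundles are trivial over $\Lambda\setminus\{\sigma\}$, which lies in the cell $\C_\sigma$. If $\Lambda$ is disconnected, it is a disjoint union of two proper open subsets, and we are done.

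Suppose that $\Lambda$ is connected. By a theorem of R.~L.~Moore, a nondegenerate metric continuum that is separated by every pair of its points is a circle \cite[Chapter IX]{Nadler}. So $\Lambda\setminus\{\sigma,\hat\sigma\}$ is connected for some $\sigma\ne\hat\sigma$ in $\Lambda$. Orient a given bundle over $\Lambda\setminus\{\sigma\}$ and over $\Lambda\setminus\{\hat\sigma\}$. After reversing one of the orientations if necessary, they agree on the connected intersection, and so they define an orientation over $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Embed $\F_d$ in a Euclidean space. The two vanishing statements are clear if $\Lambda$ is a circle. Otherwise, by Lemma \ref{lem:orient}, Lemma \ref{lem:frames} applies to the first projection $P_\delta(\Lambda)\to\F_d$. So $x^m=0$ and $r(1-L_\CC)=0$ on $P_\delta(\Lambda)/\tau$ for all $\delta$. Proposition \ref{prop:BU} gives $\cH^n(\Lambda;\FF_2)=0$ for $n\ge m$. If $\Hom(\cH^n(\Lambda;\Z),\Z)\ne0$, then Proposition \ref{prop:K} and \eqref{eqn:r} give $\lfloor n/2\rfloor\le\nu$. This proves (ii).

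Finally, let $\Lambda$ be any compact antipodal set that is not maximal. After a translation, $\Lambda\subset\C_{\sigma_-}$. The map
\begin{equation}\label{eqn:diff}
 P_\delta(\Lambda)\to\Omega_d,\qquad(\sigma,\hat\sigma)\mapsto u_\sigma^{-1}u_{\hat\sigma},
\end{equation}
intertwines $\tau$ and $\iota$. By Theorem \ref{thm:iota}, $x^{m-1}=0$ on $P_\delta(\Lambda)/\tau$. Proposition \ref{prop:BU} then gives $\cH^{m-1}(\Lambda;\FF_2)=0$, which completes the proof of (i).
\end{proof}

\section{Proofs of Theorems \ref{thm:groups} and \ref{thm:QI}}\label{sec:groups}

By Bestvina--Mess \cite{BM}, a hyperbolic group $\G$ satisfies
\begin{equation}\label{eqn:BM}
 H^q(\G;R\G)\cong\cH^{q-1}(\partial_\infty\G;R)\qquad\text{for }q\ge2 .
\end{equation}
These groups do not change on passing to a subgroup of finite index. If $\G$ is virtually torsion-free, then $\vcd_R\G$ is the largest $q$ with $H^q(\G;R\G)\ne0$. By Selberg's lemma this applies to all hyperbolic subgroups of $\SL(d,\R)$.

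\begin{proof}[Proof of Theorem \ref{thm:groups}]
Let $\Lambda\cong\partial_\infty\G$ be the limit set. Part (ii) and the inequality in (i) follow from \eqref{eqn:BM} and Theorem \ref{thm:main}.

Suppose that $\vcd_{\FF_2}\G=m$. Then $\cH^{m-1}(\Lambda;\FF_2)\ne0$, so $\Lambda$ is maximally antipodal. A proper closed subset $A\subset\Lambda$ is antipodal but not maximal, so
\begin{equation}\label{eqn:proper}
 \cH^n(A;\FF_2)=0\qquad\text{for all }n\ge m-1.
\end{equation}
Hence $\Lambda$ is not a disjoint union of two proper closed subsets, and $\G$ is one-ended. A quasiconvex subgroup $\G'$ of infinite index is hyperbolic, and its boundary is a proper closed subset of $\partial_\infty\G$. So $\vcd_{\FF_2}\G'<m$, by \eqref{eqn:BM} and \eqref{eqn:proper}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:log}]
The group $H^q(\G;\Z\G)\otimes\QQ=H^q(\G;\QQ\G)$ is nonzero. We check that $H^q(\G;\Z\G)$ has a nonzero homomorphism to $\Z$. For a Poincar\'e duality group it is infinite cyclic. For a Coxeter group it is a direct sum of finitely generated abelian groups, by Davis's formula \cite[\S8.5]{Davis}.

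In the last case, pass to a torsion-free subgroup of finite index with $H^q(\G;\QQ)\ne0$. Since $q$ is the rational cohomological dimension, the augmentation induces a surjection $H^q(\G;\QQ\G)\to H^q(\G;\QQ)$. So $H^q(\G;\Z\G)$ has infinite image in the finitely generated group $H^q(\G;\Z)$.

In each case Theorem \ref{thm:groups}(ii) gives $q\le2\nu+2$. Finally, $2^{\nu+1}\le d+1$. For $\nu=1$ this is the assumption $d\ge3$, and for $\nu\ge2$ it holds because $d\equiv0,\pm1\bmod2^{\nu+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:QI}]
By \cite{KLP}, the embedding induces a homeomorphism from $\partial_\infty Z$ onto a compact antipodal set $\Lambda\subset\F_d$. Let $A\subset\Lambda$ be a proper closed subset, and let $n\ge m$. In the exact sequence
\[
 \cH^{n-1}(A;\FF_2)\to\cH^n(\Lambda,A;\FF_2)\to\cH^n(\Lambda;\FF_2),
\]
both outer terms vanish by Theorem \ref{thm:main}(i). This proves the first assertion. The second is a case of Theorem \ref{thm:main}(ii).
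\end{proof}

\section{Some further remarks}\label{sec:further}

For $m=2$ we recover Dey's answer to Sambarino's question, with a uniform proof that includes $d=5$. If a Borel Anosov group $\G$ is not virtually free, its boundary contains a circle \cite{BK}. By Corollary \ref{cor:circle}, this circle is the whole boundary. So $\G$ is virtually a surface group, by the work of Tukia, Gabai and Casson--Jungreis; see \cite[Theorem 5.4]{KB}.

Theorem \ref{thm:iota} also excludes some boundaries that the dimension bounds allow. The argument is in the spirit of the obstructor dimension of Bestvina--Kapovich--Kleiner \cite{BKK}.

\begin{proposition}
Suppose that the boundary of a Borel Anosov subgroup of $\SL(d,\R)$ properly contains a copy of the $n$-skeleton of the $(2n+2)$-simplex. Then $m\ge2n+2$.
\end{proposition}

\begin{proof}
Let $Y$ be this copy, regarded as a subset of $\F_d$. By the van Kampen--Flores theorem, $x^{2n}\ne0$ on $P_\delta(Y)/\tau$ for small $\delta$; see \cite{BKK}. As $Y$ is antipodal but not maximal, \eqref{eqn:diff} and Theorem \ref{thm:iota} give $2n<m-1$.
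\end{proof}

The hypothesis holds when the boundary is the $n$-dimensional Menger compactum. So for $d\equiv7,8,9\bmod16$, the Menger curve is the only Menger compactum of positive dimension that is not excluded as the boundary of a Borel Anosov subgroup. We do not know whether it occurs, for these or any other values of $d$.

\end{document}
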